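\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H^3}
\newcommand{\G}{\Gamma}
\newcommand{\ba}{\backslash}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bp}{\mathbf p}
\newcommand{\bv}{\mathbf v}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\psum}{\sideset{}{^*}\sum}

\begin{document}

\title[Apollonian packings and the escape of waves]{Apollonian circle packings and the escape of waves from the convex core}
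\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded Apollonian circle packing has $c\,T^\alpha+o(T)$ circles of curvature at most $T$, where $\alpha=1.30568\ldots$ is the dimension of its residual set. The same holds, per period, for the packing between two parallel lines. The best previous error term had exponent $(\alpha+1)/2=1.1528\ldots$, and the exponent $1$ is that of the continuous spectrum. The main ingredient is a bound for the energy that a wave of high frequency, emitted by a horosphere or by a geodesic plane, leaves behind in the convex core of the Apollonian orbifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Four pairwise tangent circles with six different points of contact leave four curvilinear triangles between them. Inscribe a circle in each triangle, do the same in the triangles so created, and continue indefinitely. The result is an {\it Apollonian circle packing}. In this paper $\cP$ is either a bounded packing, whose outer circle is given negative curvature, or the {\it strip packing}, which lies between two parallel lines.

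\medskip
\noindent{\bf Counting circles by curvature:}
Write $b_C$ for the curvature of $C\in\cP$ and $N^{\cP}(T)$ for the number of circles with $b_C\le T$. In the strip packing, circles are counted modulo translation. Let $\alpha=1.30568\ldots$ be the Hausdorff dimension of the residual set $\Lambda$ of $\cP$ (see \cite{McM}).

Boyd \cite{Boyd82} proved that $N^{\cP}(T)=T^{\alpha+o(1)}$, and Kontorovich and Oh \cite[Theorem 1.1]{KO} obtained the asymptotic formula
\begin{equation}\label{ko}
N^{\cP}(T)\sim c_{\cP}\,T^\alpha,\qquad c_{\cP}>0 .
\end{equation}
Power savings were found by Lee and Oh \cite{LO} and by Vinogradov \cite{Vin}. The work of Kontorovich and Lutsko \cite{KL}, with the spectral gap of Kelmer, Kontorovich and Lutsko \cite{KKL}, lowered the exponent of the error to $(3\alpha+2)/5=1.1834\ldots$. The best result known to us is due to Edwards \cite{Ed}. For bounded packings he obtains the error
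$$O\big(T^{(\alpha+1)/2}(\log T)^{1/4}\big),\qquad (\alpha+1)/2=1.1528\ldots,$$
and the exponent $(\alpha+2)/3=1.1018\ldots$ in mean square. His first exponent is also that of the orbit counting theorem of Lax and Phillips \cite{LP}.

The continuous spectrum of the Laplacian corresponds to the exponent $1$, which has been reached only for smoothed counts (see \cite{KL}). We show that the sharp count does slightly better than this.

\begin{Thm}\label{main}
Let $\cP$ be a bounded Apollonian circle packing or the strip packing. As $T\to\infty$,
$$N^{\cP}(T)=c_{\cP}\,T^{\alpha}+o(T).$$
\end{Thm}

\noindent{\bf Remarks:}
\begin{enumerate}
\item It follows that $N^{\cP}(T+Y)-N^{\cP}(T)\sim\alpha c_{\cP}T^{\alpha-1}Y$ whenever $T^{2-\alpha}\le Y=o(T)$. Here $2-\alpha=0.6943\ldots$.
\item The only numerical information used is $1<\alpha<4/3$. The packing need not be integral.
\item We obtain no rate in $o(T)$, and we do not claim that this is the true order of the error. A conjecture of Jakobson and Naud for surfaces \cite{JN} suggests the exponent $\alpha/2$, after secondary terms are removed. Any error $O(T^{1-\eta})$ would imply that $\sum_{b_C>0}b_C^{-s}$ has no pole other than $\alpha$ in $\Re s>1-\eta$, and we do not prove this. The fractal uncertainty principle of Cohen \cite{Co} does not apply directly, because $\Lambda$ contains circles.
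\end{enumerate}

\medskip
\noindent{\bf High frequencies of the counting function:}
Put $\beta=\alpha-1$ and $D=\partial^4(\partial-\beta)$, where $\partial=d/dr$. For $H\ge1$, an {\it $H$-pulse} is a function $f=DF$ with $F$ real, smooth and supported in $[-1/H,1/H]$. The difference between a sharp and a smooth cut-off is essentially a sum of convolutions of $H$-pulses over dyadic $H$. For these we save a power of $H$.

\begin{Thm}\label{high}
There are $\eta>0$ and $T_0$ such that for all $H$-pulses $f,g$ and all $T\ge T_0H^3$,
$$\sum_{b_C>0}\frac1{b_C}\,(f*g)\Big(\log\frac T{b_C}\Big)\ll H^{-2-\eta}\,\|f'\|_\infty\|g\|_\infty .$$
\end{Thm}

Conservation of energy alone gives the factor $H^{-1}$ here, and that leads to the exponent $(\alpha+1)/2$.

\medskip
\noindent{\bf Escape of expanding wave fronts:}
Let $\G$ be the group of all isometries of $\bH=\{(x,y):x\in\mathbb C,\ y>0\}$ preserving $\cP$, and let $\cK_0$ be the convex hull of $\Lambda$. Let $\sigma_C$ be the signed distance from the plane $\Pi_C$ bounded by $C$, positive on the side of $\cK_0$. The sum in Theorem \ref{high} is a pairing of two solutions of the wave equation on $\G\ba\bH$:
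$$U^f(z,\tau)=\sum_{\gamma\in\G_\infty\ba\G}2y(\gamma z)\,f(\tau+\log y(\gamma z)),\qquad
V^g(z,\tau)=\sum_{C\in\cP}\frac{g(\tau-\sigma_C(z))}{\cosh\sigma_C(z)} .$$

\begin{Thm}\label{escape}
There are $\eta>0$ and $\tau_0$ such that for every $H$-pulse $f$ and every $\tau\ge\frac32\log H+\tau_0$,
$$\int_{\G\ba\cK_0}\big(|U^f(z,\tau)|^2+|V^f(z,\tau)|^2\big)\,dz\ll H^{-2-\eta}\|f\|_\infty^2 .$$
\end{Thm}

The proof is an induction on the frequency, in four steps.
\begin{enumerate}
\item Shortly before time $\frac32\log H$ we discard the rays that have left the core. The energy in the core at all later times is then bounded by the number of pairs of fronts that are tangent to within $1/H$.
\item Two fronts are nearly tangent along the plane that bisects their sources. By convexity, the proportion of that plane lying near $\cK_0$ decreases with the distance. So it is enough to count pairs at precisions $1/Z$ with $Z\le H^{1/2}$.
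\item The count at precision $1/Z$ is bounded by energies at frequencies below $Z$, plus a main term of relative size $Z^{3\alpha-4}$. This closes the induction and gives $H^{-2+\e}$.
\item A bisecting plane cannot follow the boundary of $\cK_0$ for long. This gives the last factor $H^{-\eta}$.
\end{enumerate}

The use of the wave equation goes back to Lax and Phillips \cite{LP}. Our pairing formula is a time-dependent form of the period identity of Edwards \cite{Ed}, where the sums $V^g(\cdot,0)$ and the bound \eqref{few} also occur. That neighborhoods of the limit set govern decay at high frequency is the theme of Dyatlov and Zahl \cite{DZ}. Step (3) is a high--low argument in the sense of Guth, Solomon and Wang \cite{GSW}. Step (4) uses a Margulis function, as in \cite{EMM} and, for geodesic planes, \cite{MO}.

Implied constants may depend on $\cP$ and on parameters that have been fixed.

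\section{Reduction to a pairing of two waves}
\subsection{The symmetry group}
Let $p\cdot q$ be the Lorentz form of signature $(1,3)$ on $\R^4$, and identify $\bH$ with the upper sheet of $z\cdot z=1$. Each $z\in\bH$ defines a Euclidean norm by $|p|_z^2=2(p\cdot z)^2-p\cdot p$, and $|p|_{z'}\le e^{d(z,z')}|p|_z$. Define vectors $\xi$ and $v_C$ by
$$\xi\cdot z=\frac1{2y},\qquad v_C\cdot z=\sinh\sigma_C(z).$$
Then $\xi\cdot\xi=0$, $v_C\cdot v_C=-1$ and $2v_C\cdot\xi=b_C$. For $C\ne C'$ we have $v_C\cdot v_{C'}\ge1$, with equality exactly for tangent circles. The closed $R$-neighborhood of $\cK_0$ is the convex set
$$\cK_R=\{z: v_C\cdot z\ge-\sinh R\text{ for all }C\in\cP\}.$$
The half-space over a disc that misses $\Lambda$ lies outside $\cK_0$. Hence, in any upper half-space coordinates,
\begin{equation}\label{near}
(x,y)\in\cK_R\quad\Longrightarrow\quad\dist(x,\Lambda)\le e^Ry .
\end{equation}
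The discs of $\cP$ are disjoint, and those with $\sigma_C(z)\le R$ have visual area $\gg_R1$ from $z$. Hence, uniformly in $z$,
\begin{equation}\label{few}
\#\{C:\sigma_C(z)\le R\}\ll_R1 .
\end{equation}

The group $\G$ contains the Apollonian group with finite index. It is geometrically finite with limit set $\Lambda$, so $\G\ba\cK_R$ has finite volume, and $\G\xi$ has no accumulation point in $\R^4$ (see \cite[\S2]{KO}). It is transitive on the circles and on the points of tangency, which are its parabolic fixed points. The stabilizer $\G_C$ acts on $\Pi_C$ as a lattice. {\it Strip coordinates} are upper half-space coordinates in which two circles of $\cP$ are the lines $\Im x=0$ and $\Im x=1$.

We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the inner product and norm of $L^2(\G\ba\bH)$. Let $\Delta\ge0$ be the Laplacian and $\cL=\Delta-1$. Besides \eqref{ko}, we quote three results.
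\begin{itemize}
\item $1.300<\alpha<1.315$, by Boyd \cite{Boyd73a,Boyd73b}.
\item The negative spectrum of $\cL$ on $L^2(\G\ba\bH)$ consists of the simple eigenvalue $-\beta^2$, by \cite{LP}, \cite{Su} and \cite{KKL}.
\item The corresponding unit eigenfunction $\phi_0>0$ is the integral over $\Lambda$ of the $\alpha$-th power of the Poisson kernel, and is $O(y^{1-\alpha})$ on $\cK_0$ as $y\to\infty$ in strip coordinates (\cite{Su}; see also \cite[Appendix]{KO}).
\end{itemize}
Projection to $\cK_0$ does not decrease $\phi_0$, so $\phi_0$ is bounded. The mean over spheres of radius $r$ is the operator
\begin{equation}\label{mean}
A_r=\frac{\sin(r\sqrt{\cL})}{\sqrt{\cL}\,\sinh r},\qquad \|A_r\|=\frac{\sinh\beta r}{\beta\sinh r}\ll e^{(\alpha-2)r}.
\end{equation}
Since $\alpha<4/3$, we can fix $\omega\in(0,\frac12)$ and $\eta_0\in(0,1)$ with
\begin{equation}\label{omega}
(1+\omega)(2-\alpha)\ge1+\eta_0,\qquad 2(1+\omega)\beta\le1-\eta_0 .
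\end{equation}

\subsection{Sources and waves}
Let $\cO$ be either of the orbits $\G\xi$ and $\{v_C:C\in\cP\}$. We call its elements {\it sources}, and treat both orbits at once. For $p\in\cO$ define $\sigma_p$ by
$$p\cdot z=\ell(\sigma_p(z)),\qquad \ell(\sigma)=\tfrac12\big(e^\sigma+(p\cdot p)e^{-\sigma}\big).$$
Thus $\sigma_\xi=-\log y$ and $\sigma_{v_C}=\sigma_C$. The gradient lines of $\sigma_p$ are geodesics, called the {\it rays} of $p$. They are parametrized by the time $\sigma_p$, and the point at time $0$ is the {\it foot}. The metric is $d\sigma^2+(\ell'(\sigma)/\ell'(0))^2ds_0^2$, where $ds_0^2$ is the metric on the surface of feet. So for real $f\in C_c^\infty(\R)$ the functions
$$u_p^f(z,\tau)=\frac{f(\tau-\sigma_p(z))}{\ell'(\sigma_p(z))},\qquad W^f=\sum_{p\in\cO}u_p^f$$
are annihilated by $\square=\partial_\tau^2+\cL$. The sum is locally finite, and equals $U^f$ or $V^f$ according to the orbit.

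Let $\fm=\sum_{b_C>0}b_C^{-1}\delta_{\log b_C}$, a measure on $\R$.

\begin{Lem}\label{pairing}
There are $c_0>0$ and $L_0$ such that for smooth $f,g$ supported in $[-1,1]$ and $L\ge L_0$,
$$\la U^{f'}(L),V^g(0)\ra+\la U^f(L),V^{g'}(0)\ra=c_0\,(f*g*\fm)(L).$$
\end{Lem}
\begin{proof}
The translations in $\G_\infty$ have finite index in it. Unfolding $U$, we get a constant times a sum over circles modulo translation. If $C$ has center $0$ and curvature $b\ne0$, put $\sigma=\sigma_\xi$ and $\rho=\sigma_C$. Then $\sinh\rho=(b^2(|x|^2+y^2)-1)/(2by)$, and integrating out $\arg x$ gives $dz=2\pi|b|^{-1}e^\sigma\cosh\rho\,d\sigma\,d\rho$. Hence
$$\int_{\bH}u_\xi^f(L)\,u_{v_C}^g(0)\,dz=\frac{4\pi}{|b|}\iint f(L-\sigma)g(-\rho)\,d\sigma\,d\rho .$$
For $b>0$ the domain is $\sigma+\rho\ge\log b$. Replacing $f$ by $f'$, or $g$ by $g'$, then gives $4\pi b^{-1}(f*g)(L-\log b)$. For $b<0$ the domain is $\sigma-\rho\ge\log|b|$. It contains the support of the integrand when $L$ is large, so the contribution is a multiple of $\int f'\int g+\int f\int g'=0$. For a line the volume per period is again a multiple of $e^\sigma\cosh\rho\,d\sigma\,d\rho$ and the domain is $\R^2$, so this contribution vanishes too.
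\end{proof}

\subsection{Mollifiers}
Let $P$ be a differential operator on $\R$ with constant coefficients. If a distribution $a$ supported in a compact interval satisfies $a*q=0$ for all $q\in\ker P$, then $a=PF$ with $F$ supported in the same interval. For smooth $F$ supported in $[-1/H,1/H]$, integration gives $\|F^{(j)}\|_\infty\ll H^{j-5}\|DF\|_\infty$ for $j\le5$.

\begin{Lem}\label{moll}
For each $N$ there are real functions $\Phi_H$, $H\ge1$, supported in $[-1/4H,1/4H]$, with $\|\Phi_H^{(j)}\|_\infty\ll_{N,j}H^{j+1}$ and $\Phi_H*q=q$ for all $q\in\ker D^N(\partial+1)$.
\end{Lem}
\begin{proof}
After rescaling, the kernel is that of $\partial^{4N}(\partial-\beta\e)^N(\partial+\e)$ with $\e=1/H$. It is translation invariant and has a basis depending continuously on $\e\in[0,1]$. Fix a bump function $\varrho\ge0$ supported in $[-\frac14,\frac14]$. Let $q_\e$ be the element of the kernel that represents evaluation at $0$ for the inner product of $L^2(\varrho\,dr)$. Take $\Phi_H(r)=H\,(\varrho q_\e)(-Hr)$.
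\end{proof}

\section{Geometry of wave fronts near the convex hull}
Fix $p_0\in\cO$ and $o\in\cK_0$. Given a compact set $\Omega$ of feet of $p_0$, call a ray of $p$ {\it anchored} if its foot lies in $\gamma\Omega$ for some $\gamma\in\G$ with $\gamma p_0=p$.

\begin{Lem}\label{rays}
One can choose $\Omega$ and $R_0\ge1$ so that the following hold.
\begin{enumerate}
\item If a ray lies in $\cK_\rho$ at a time $\sigma\ge\rho+3$, then it is anchored, and it lies in $\cK_{R_0}$ at all times in $[0,\sigma-\rho]$.
\item For any $z\in\bH$, at most $O(e^{\alpha r})$ sources have an anchored ray that reaches $z$ at a time in $[0,r]$.
\item The feet of the rays of $p$ that lie in $\cK_R$ at time $r\ge0$ have area $O_R(e^{(\alpha-2)r})$ modulo $\G_p$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) The ray of $\xi$ through $(x,y)$ has foot $(x,1)$, and \eqref{near} gives $\dist(x,\Lambda)\le1$. This confines the foot to a compact set modulo $\G_\xi$. For $v_C$, take strip coordinates in which $C$ is the real line. The ray with foot $(x_0,a)$ is $\sigma\mapsto(x_0+ia\tanh\sigma,\ a/\cosh\sigma)$. By \eqref{near}, $a\tanh\sigma-1\le e^\rho a/\cosh\sigma$, so $a<2$. This holds at every cusp of $\G_C$, so the foot lies in a compact set modulo $\G_C$. This defines $\Omega$. The points $z_t$ of the ray satisfy
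$$z_t\sinh\sigma=z_0\sinh(\sigma-t)+z_\sigma\sinh t .$$
For $0\le t\le\sigma-\rho$ and any $C'$ this gives $v_{C'}\cdot z_t\ge-O(1)-e^{-\rho}\sinh\rho\ge-O(1)$.

(2) Such a source is $\gamma p_0$ with $d(z,\gamma o)\le r+O(1)$. The unit balls about the points $\gamma o$ have bounded overlap, and $\phi_0$ has the same positive integral over each. By the mean value property, its integral over a ball of radius $r+O(1)$ about $z$ is $O(e^{\alpha r}\phi_0(z))$, and $\phi_0$ is bounded.

(3) For $r<R+3$ the area is bounded, by \eqref{near} or because $\G_C$ is a lattice. Otherwise we may take the feet in $\Omega$. The endpoints $x$ or $x_0+ia$ of the rays lie within $O_R(e^{-r})$ of $\Lambda$. As $\Lambda$ has zero area, its $\e$-neighborhood has area $\ll\e+\sum_{b_C>0}\min(b_C^{-2},\e/b_C)$, per period in the strip case. This is $O(\e^{2-\alpha})$ by \eqref{ko}.
\end{proof}

A {\it pair} will mean $\bp=(p,p')\in\cO^2$ where $p\ne p'$, and $p,p'$ are not the vectors of two tangent circles. We can write
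\begin{equation}\label{mw}
p=\lambda m+\lambda'w,\qquad p'=\lambda m-\lambda'w,
\end{equation}
with $m\in\bH$, $w\cdot w=-1$, $m\cdot w=0$, $\lambda=\lambda_\bp>0$ and $\lambda'=(\lambda^2-p\cdot p)^{1/2}$. The {\it bisecting plane} $\{\sigma_p=\sigma_{p'}\}$ is $w^\perp\cap\bH$.

For each $Z$ there are only finitely many $\G$-orbits of pairs with $\lambda_\bp\le Z$. Indeed, if $p=\xi$, the points of $\G\infty\setminus\{\infty\}$ are bounded modulo $\G_\xi$, so a bound on $\xi\cdot p'$ bounds $p'$ modulo $\G_\xi$. If $p$ is the real line in strip coordinates, the discs not tangent to it are disjoint hyperbolic discs in $\Im x>0$ of radius $\operatorname{arcoth}(p\cdot p')$, and they avoid a horodisc at every cusp of $\G_p$.

In particular $\lambda'\asymp\lambda\gg1$. The numbers $v_C\cdot p$ are bounded below, so after increasing $R_0$ we have $m\in\cK_{R_0}$ for all pairs. Let $\nu(\vartheta)$, $\vartheta\in\R/2\pi\mathbb Z$, be the unit vectors at $m$ tangent to the bisecting plane. For $R\ge R_0$ and $r\ge0$ put
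$$z(r,\vartheta)=m\cosh r+\nu(\vartheta)\sinh r,\qquad E_\bp(r,R)=\{\vartheta: z(r,\vartheta)\in\cK_R\}.$$
By convexity,
\begin{equation}\label{mono}
E_\bp(r,R)\subset E_\bp(r',R)\qquad\text{for }0\le r'\le r .
\end{equation}
We write $\sum^*$ for a sum over $\G$-orbits of pairs, each weighted by the reciprocal of the order of its stabilizer.

Fix $t_0\ge\max(R_0+7,L_0)$ and put $t_H=t_0+(1+\omega)\log H$. The quantity that controls all our estimates is
\begin{equation}\label{defE}
\cE(H)=H^{-\eta_0}+\psum_{\lambda_\bp\le R_1H^\omega}\lambda_\bp^{-2}\,|E_\bp(\log H,R_1)| ,
\end{equation}
where the constant $R_1\ge R_0$ is fixed by the next lemma.

\begin{Lem}\label{count}
Let $R=R_0+6$, $t_0\le t\le t_H$ and $X=e^t$. Let $P(z)$ be the number of $(p,p')\in\cO^2$ such that $\sigma_p(z),\sigma_{p'}(z)\in[t-R,t+R]$ and $|p-p'|_z\le2X/H$. If $R_1$ is large enough, then
$$\int_{\G\ba\cK_R}P(z)\,dz\ll X^\alpha+X^2H^{-1}\cE(H).$$
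\end{Lem}
\begin{proof}
Unfold the integral. The terms with $p=p'$ contribute $O(X^\alpha)$ by Lemma \ref{rays}(3).

For tangent circles use strip coordinates, in which $p\cdot z=\Im x/y$ and $p'\cdot z=(1-\Im x)/y$. The conditions give $y\asymp1/X$ and $|\Im x-\frac12|\ll1/H$. They also give $H\le X$, because $|p-p'|_z\ge2$. So $\dist(x,\Lambda)\ll1/H$ by \eqref{near}. The line $\Im x=\frac12$ is a union of diameters of the largest discs, so $x$ is within $O(1/H)$ of a point where two of them touch. The volume per period is $O(X^2H^{-2})$.

For a pair $\bp$, write $z=m\cosh r+\nu\sinh r$ with $\nu$ a unit vector at $m$. We have
$$2\lambda'\le|p-p'|_z\le 2X/H,\qquad 2\lambda\cosh r=(p+p')\cdot z\asymp X,$$
and $2\lambda'|w\cdot\nu|\sinh r=|(p-p')\cdot z|\ll X/H$. Hence $\lambda\ll H^\omega$, $e^r\asymp X/\lambda\gg H$ and $|w\cdot\nu|\ll1/H$. Let $\nu(\vartheta)$ be the vector nearest to $\nu$. Then $z(\log H,\vartheta)$ is within $O(1)$ of the segment $[m,z]\subset\cK_R$, so $\vartheta\in E_\bp(\log H,R_1)$. These $z$ fill a volume $\ll(X/\lambda)^2H^{-1}|E_\bp(\log H,R_1)|$.
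\end{proof}

\section{Cut-off waves and spectral bounds}
Fix a $\G$-invariant smooth function $\chi$ with bounded derivatives, equal to $1$ on $\cK_{R_0}$ and supported in $\cK_{R_0+1}$. Fix a smooth $\zeta$ on $\R$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Given $t\ge t_0$, let $\chi_p$ be the function that is constant on the rays of $p$ and agrees with $\chi$ where $\sigma_p=t$. For smooth $h$ supported in $[-1,1]$ define
$$Y^h(\tau)=\zeta(\tau-t)\sum_{p\in\cO}\chi_p\,u_p^h(\tau),\qquad G^h=\square Y^h .$$
By Lemma \ref{rays}(1),
\begin{equation}\label{agree}
Y^h(\tau)=W^h(\tau)\quad\text{on }\cK_\rho,\qquad\text{if }\tau\ge t+\rho+2 .
\end{equation}
Also $G^h(\tau)$ vanishes for $\tau\le t+1$ and is supported in $\cK_{\tau-t+R_0+2}$.

\begin{Lem}\label{source}
The integral $\int e^{\tau-t}\|G^h(\tau)\|\,d\tau$ is finite. If $h=F'''$ with $F$ supported in $[-1/H,1/H]$, and $t_0\le t\le t_H$, then it is
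$$\ll\|h'\|_\infty\big(H^{-1}e^{(\alpha-2)t}+H^{-2}\cE(H)\big)^{1/2}.$$
\end{Lem}
\begin{proof}
Put $X=e^t$. Since $\nabla\chi_p\perp\nabla\sigma_p$, we have $G^h=G_1+G_2$, where
$$G_1=\sum_p\chi_p\big(2\zeta'u_p^{h'}+\zeta''u_p^h\big),\qquad G_2=\zeta\sum_p(\Delta\chi_p)\,u_p^h .$$
Suppose that $h$ is supported in $[-1/H,1/H]$, and let $\Sigma=\sum_p\mathbf 1_{\operatorname{supp}\chi_p}|u_p^h(\tau)|$ with $\tau\ge t+1$. By Lemma \ref{rays},
$$\|\Sigma\|_{L^1}\ll H^{-1}X^{\alpha-2}e^\tau\|h\|_\infty,\qquad\|\Sigma\|_{L^\infty}\ll e^{(\alpha-1)\tau}\|h\|_\infty .$$
Thus $Y^h$, its time derivatives and $\Delta Y^h$ are square integrable. The form of the metric gives $|\Delta\chi_p|\ll e^{-2(\sigma_p-t)}$, so
$$\|G_2(\tau)\|\ll H^{-1/2}X^\beta e^{-(2-\alpha/2)(\tau-t)}\|h\|_\infty .$$
As $2-\alpha/2>1$, the first assertion follows. For $t\le t_H$, the contribution of $G_2$ is $O(H^{-1-\eta_0/2}\|h'\|_\infty)$ by \eqref{omega}, which is acceptable.

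The term $G_1$ vanishes unless $1\le\tau-t\le2$. For such $\tau$ we can write $\chi_pu_p^h=X^{-1}a_p\,h(\tau-\sigma_p)$. Here $(a_p)$ is an equivariant family of functions with bounded derivatives, and $a_p$ is supported in $\cK_{R_0+5}\cap\{-1\le\sigma_p-t\le4\}$. We claim that
\begin{equation}\label{orth}
\int_\R\Big\|\sum_pa_p\,h(\tau-\sigma_p)\Big\|^2d\tau\ll H^{-1}\|h\|_\infty^2\int_{\G\ba\cK_{R_0+6}}P(z_0)\,dz_0 .
\end{equation}
Applying this to $h$ and $h'$, and using Lemma \ref{count}, completes the proof.

To prove \eqref{orth}, insert a radial bump function $\varrho_{z_0}$ of mass one supported in the unit ball about $z_0$, and integrate over $z_0$ last. For fixed $z_0$ we get
$$\sum_{p,p'}\int_{\bH}\varrho_{z_0}\,a_pa_{p'}\,\mathsf h(S)\,dz,\qquad S=\sigma_p-\sigma_{p'},$$
where $\mathsf h$ is the autocorrelation of $h$. It is $O(H^{-1}\|h\|_\infty^2)$, and it is the sixth derivative of a function that is $O(H^{-7}\|h\|_\infty^2)$ and is supported in $[-2/H,2/H]$.

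Put $\mu=|p-p'|_{z_0}/X$. On the ball, $\sigma_p=\ell^{-1}(p\cdot z)$ with $p\cdot z\asymp|p|_z\asymp X$, so each derivative of $S$ is $O(\mu)$. Conversely, the identity
\begin{equation}\label{recover}
p=\ell(\sigma_p)\,z-\ell'(\sigma_p)\,\nabla\sigma_p
\end{equation}
shows that $|S|+|\nabla S|\gg\mu$. If $H\mu$ is large, then $|\nabla S|\gg\mu$ wherever $|S|\le2/H$. Six integrations by parts along $\nabla S/|\nabla S|^2$ therefore bound the term $(p,p')$ by $O(H^{-1}\|h\|_\infty^2(1+H\mu)^{-6})$.

Finally, cut $(\R^4,|\cdot|_{z_0})$ into cubes of side $X/H$, and let $n_Q$ count the contributing sources in the cube $Q$. Since $2n_Qn_{Q'}\le n_Q^2+n_{Q'}^2$, we get $\sum_{p,p'}(1+H\mu)^{-6}\ll\sum_Qn_Q^2\le P(z_0)$.
\end{proof}

By \eqref{omega},
\begin{equation}\label{sat}
H^{-1}e^{(\alpha-2)t_H}\ll H^{-2}\cE(H).
\end{equation}

\begin{Prop}\label{energy}
For every $H$-pulse $f$, uniformly in $\rho\ge0$ and $\tau\ge\rho+t_0+2$,
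$$\int_{\G\ba\cK_\rho}|W^f(\tau)|^2\ll\big(H^{-1}e^{(\alpha-2)(\tau-\rho)}+H^{-2}\cE(H)\big)\|f\|_\infty^2 .$$
\end{Prop}
\begin{proof}
Take $t=\min(\tau-\rho-2,t_H)$. By \eqref{agree} it suffices to bound $\|Y^f(\tau)\|$. Write $f=\partial(\partial-\beta)h$ with $h=F'''$. At times $\ge t+2$,
$$Y^f=\partial_\tau Y^{h'-\beta h}=(\partial_\tau-\beta)Y^{h'} .$$
Apply Duhamel's formula to the first expression on $\phi_0^\perp$, where $\cL\ge0$, and to the second along $\phi_0$. This gives
\begin{align*}
Y^f(\tau)_\perp&=\int_t^\tau\cos\big((\tau-s)\sqrt{\cL}\big)\,G^{h'-\beta h}(s)_\perp\,ds,\\
\la Y^f(\tau),\phi_0\ra&=\int_t^\tau e^{-\beta(\tau-s)}\la G^{h'}(s),\phi_0\ra\,ds .
\end{align*}
Both multipliers are bounded by $1$. The functions $h'-\beta h$ and $h'$ are third derivatives, and their first derivatives are $O(\|f\|_\infty)$. Now use Lemma \ref{source} and \eqref{sat}.
\end{proof}

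The wave $V^g$ needs no cut-off.

\begin{Lem}\label{plane}
Let $g$ be smooth and supported in $[-1,1]$. Then $V^g(\tau)=a(g)e^{\beta\tau}\phi_0+V_\perp(\tau)$, where $\|V_\perp(\tau)\|\ll\|g\|_{L^2}$ for all $\tau$, and $V_\perp(\tau)\to0$ weakly as $\tau\to\infty$. If $g$ is a pulse, then $a(g)=0$.
\end{Lem}
\begin{proof}
Write $V=V^g$. By \eqref{few} and unfolding, $\|V(\tau)\|\ll_R\|g\|_{L^2}$ for $\tau\le R$. For $\tau<-1$ the support of $V(\tau)$ lies where $|d(z,\cK_0)+\tau|\le1$. So $V(\tau)\to0$ weakly as $\tau\to-\infty$. The wave equation now shows that $\la V(\tau),\phi_0\ra=a(g)e^{\beta\tau}$ and that $V(\tau)\perp\ker\cL$. The factor $\partial-\beta$ in a pulse makes $a(g)$ vanish. The norm bound follows from
$$V_\perp(\tau)=2\cos(\tau\sqrt{\cL})V_\perp(0)-V_\perp(-\tau).$$

By the Riemann--Lebesgue lemma, it remains to show that the spectral measure of $V_\perp(0)$ is absolutely continuous. We argue in the manner of Lax and Phillips. The quantity
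$$\la\partial_\tau V(\tau+s),\partial_\tau V(\tau)\ra+\la\cL V(\tau+s),V(\tau)\ra$$
is independent of $\tau$. Letting $\tau\to-\infty$ shows that it vanishes for $|s|>2$. The component along $\phi_0$ contributes nothing to it. So, as a function of $s$, it is the cosine transform of the sum of the spectral measures for $\sqrt{\cL}$ of $\partial_\tau V_\perp(0)$ and $\sqrt{\cL}\,V_\perp(0)$. That sum is therefore absolutely continuous. As $V_\perp(0)\perp\ker\cL$, the claim follows.
\end{proof}

In particular, for $V$ the bound of Proposition \ref{energy} holds for all $\tau\in\R$ and $\rho\ge0$. Write $\cE_U$ and $\cE_V$ for the function \eqref{defE} of the two orbits.

\begin{Prop}\label{bilinear}
\begin{enumerate}
\item For smooth $f,g$ supported in $[-1,1]$ there is a constant $c(f,g)$ with $(f*g*\fm)(L)=c(f,g)e^{\beta L}+o(1)$ as $L\to\infty$.
\item For $H$-pulses $f,g$ and $L\ge2t_H$,
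$$(f*g*\fm)(L)\ll H^{-2}\big(\cE_U(H)\cE_V(H)\big)^{1/2}\|f'\|_\infty\|g\|_\infty .$$
\end{enumerate}
\end{Prop}
\begin{proof}
Form $Y^f$ with the orbit $\G\xi$. The derivative in $\tau$ of
$$\la\partial_\tau Y^f(\tau),V^g(L-\tau)\ra+\la Y^f(\tau),V^{g'}(L-\tau)\ra$$
is $\la G^f(\tau),V^g(L-\tau)\ra$. The functions $V^g(0)$ and $V^{g'}(0)$ are supported in $\cK_1$. So for $L\ge t+3$, Lemma \ref{pairing} and \eqref{agree} give
$$c_0\,(f*g*\fm)(L)=\int_t^L\la G^f(\tau),V^g(L-\tau)\ra\,d\tau .$$
For (1), take $t=t_0$ and use Lemmas \ref{source} and \ref{plane} with dominated convergence.

For (2), take $t=t_H$. The support of $G^f(\tau)$ lies in $\cK_\rho$ with $\rho=\tau-t+R_0+2$, and $L-\tau-\rho\ge t-2(\tau-t)-O(1)$. By Proposition \ref{energy} and \eqref{sat}, the norm of $V^g(L-\tau)$ on this set is
$$\ll e^{(2-\alpha)(\tau-t)}H^{-1}\cE_V(H)^{1/2}\|g\|_\infty .$$
Since $2-\alpha<1$, Lemma \ref{source} gives the result.
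\end{proof}

\section{Counting nearly tangent wave fronts}
We have bounded energies by counts of pairs. We now bound counts of pairs by energies at lower frequencies.

Let $\bv\in\operatorname T^1(\bH)$ have base point $z$. Coordinates {\it adapted} to $\bv$ are upper half-space coordinates in which $\bv$ is the upward vector at $(0,1)$. Put $k_p=p\cdot(z+\bv)$. If $k_p>0$, there is $x_p\in\mathbb C$ such that, in adapted coordinates,
\begin{equation}\label{coord}
p\cdot(x,y)=\ell(\log(k_py))+\frac{k_p|x-x_p|^2}{2y}.
\end{equation}
Define
$$n(\bv;\tau,\theta,H)=\#\{p\in\cO: k_p>0,\ |\log k_p-\tau|\le1/H,\ |x_p|\le\theta\}.$$
The geodesic flow $g_a$ replaces $(k_p,x_p)$ by $(e^ak_p,e^{-a}x_p)$, so
\begin{equation}\label{flow}
n(g_a\bv;\tau+a,e^{-a}\theta,H)=n(\bv;\tau,\theta,H).
\end{equation}
Fix a smooth even $\psi$ with $\mathbf 1_{[-1,1]}\le\psi\le\mathbf 1_{[-2,2]}$. For a function $F$ on $\G\ba\bH$ and $0<\theta\le\frac12$ put, in adapted coordinates,
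$$\mathcal TF(\bv)=\int_{\mathbb C}F(x,1)\,\psi(|x|/\theta)\,dx .$$
Norms on $\G\ba\operatorname T^1(\bH)$ are taken with respect to the Liouville measure.

\begin{Lem}\label{radon}
For $F$ in the domain of $\cL$ we have $\|\mathcal T\cL F\|^2\ll\theta^2\|F\|\,\|\cL F\|$.
\end{Lem}
\begin{proof}
The points $(0,1)$ and $(x,1)$ are at distance $r$ when $|x|=2\sinh(r/2)$, and then $dx=2\pi\sinh r\,dr$. Let $\Psi(r)$ be the value at such an $x$ of the convolution of $\psi(|\cdot|/\theta)$ with itself. The invariance of Haar measure under horospherical translation and \eqref{mean} give, up to a constant factor,
$$\mathcal T^*\mathcal T=\int_0^\infty\Psi(r)\frac{\sin(r\sqrt{\cL})}{\sqrt{\cL}}\,dr,\qquad
\mathcal T^*\mathcal T\cL=\Psi(0)+\int_0^\infty\Psi'(r)\cos(r\sqrt{\cL})\,dr .$$
The last operator has norm $O(\theta^2)$.
\end{proof}

\begin{Lem}\label{highlow}
For each $B\ge2$ there is $A\ge1$ with the following property. Fix $K\ge4$ and $R\ge0$. Let $H$ be sufficiently large, $\theta=H^{-\omega}$ and $e^{-R}H^{1+\omega}\le e^\tau\le H^B$. Then for all $\bv$ based in $\cK_R$,
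$$n(\bv;\tau,\theta,KH)\le\frac AK\,n(\bv;\tau,4\theta,H)+Q(\bv),$$
where $Q$ is $\G$-invariant and its $L^2$-norm over these $\bv$ is $\ll_{B,K,R}e^\tau\theta H^{-1}\cE(H)^{1/2}$.
\end{Lem}
\begin{proof}
Choose $N\ge2$ with $N(1-2\omega)\ge2B+1$, and take $\Phi_H$ from Lemma \ref{moll}. Put $\varphi=\psi(KH\cdot)-\psi(KH\cdot)*\Phi_H$. It is bounded and supported in $[-1/H,1/H]$, and
\begin{equation}\label{minor}
\varphi\ge\mathbf 1_{[-1/KH,\,1/KH]}-O_N(1/K)\,\mathbf 1_{[-1/H,\,1/H]} .
\end{equation}
It is $D^N$ of a function supported in the same interval. So its successive primitives $\varphi_0=\varphi,\varphi_1,\dots,\varphi_N$ are supported there, $\varphi_j=O(H^{-j})$, and $\varphi'$ and $\varphi_1$ are $H$-pulses. Fix a bump function $\varrho\ge0$ of mass one on $[0,\frac12]$, and set
$$I(\bv)=\int\varrho(r)\,e^r\,\big(\mathcal TW^{\varphi'}(\tau+r)\big)(g_r\bv)\,dr .$$

We first bound $I$ in $L^2$. Let $F$ be $W^{\varphi_1}(\tau+r)$ times a smooth invariant cut-off that equals $1$ on $\cK_{R+2}$ and is supported in $\cK_{R+3}$. On $\cK_{R+2}$ we have $\cL F=-W^{\varphi'}(\tau+r)$. By interior elliptic estimates, $\|\cL F\|$ is bounded by the norms of $W^{\varphi'}$ and $W^{\varphi_1}$ on $\cK_{R+4}$. Since $\|\varphi_1\|_\infty\ll H^{-1}$ and $\|\varphi'\|_\infty\ll_KH$, Proposition \ref{energy}, \eqref{sat} and Lemma \ref{radon} show that the norm of $I$ over $\cK_R$ is $\ll\theta H^{-1}\cE(H)^{1/2}$.

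Next we compute the contribution $I_p$ of one source to $I(\bv)$. It vanishes unless $\sigma_p(z)=\tau+O(1)$, and by Lemma \ref{rays} there are $O(e^{\alpha\tau})$ such sources. Let $c>0$ be a small absolute constant.

Suppose that $k_p<ce^\tau$. By \eqref{recover}, along the geodesic $g_r\bv$ we have $e^rk_p=\ell(\sigma_p)+\ell'(\sigma_p)\partial_r\sigma_p$, so $\partial_r\sigma_p<0$ there. In the integral $I_p$ the argument of $\varphi'$ is $\tau+r-\sigma_p(e^rx,e^r)$, and its $r$-derivative is at least $1-O(\theta)$. Integrating by parts $N+1$ times in $r$ gives $I_p\ll e^{-\tau}H^{-N}$.

Suppose that $k_p\ge ce^\tau$. Polar coordinates about $x_p$ and \eqref{coord} give
$$\mathcal Tu_p^{\varphi'}(\tau)(\bv)=\frac{2\pi}{k_p}\int_0^\infty\varphi'(\tau-\log k_p-s)\,M(s)\,ds .$$
Here $M(s)$ is the mean of $\psi(|\cdot|/\theta)$ over the circle about $x_p$ whose squared radius is $2k_p^{-1}(\ell(\log k_p+s)-\ell(\log k_p))$, and only bounded $s$ matter. A circular mean is an even smooth function of the radius, so $M^{(j)}=O(\theta^{-2j})$. After $N$ integrations by parts, the integral equals
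$$\sum_{j<N}\varphi_j(\tau-\log k_p)\,M^{(j)}(0)+O\big((H\theta^2)^{-N}\big).$$
The term $j=0$ is $\varphi(\tau-\log k_p)\psi(|x_p|/\theta)$. The other terms are $O(H^{2\omega-1})$, and they vanish unless $|\tau-\log k_p|\le1/H$ and $|x_p|\le2\theta$. The same computation applies to $g_r\bv$ at time $\tau+r$, with $(e^rk_p,e^{-r}x_p)$ in place of $(k_p,x_p)$.

Sum over $p$ and use \eqref{minor}. For $H$ large in terms of $K$ we obtain
$$n(\bv;\tau,\theta,KH)\le\frac AK\,n(\bv;\tau,4\theta,H)+O\big(e^\tau|I(\bv)|+e^{\alpha\tau}H^{-N(1-2\omega)}\big),$$
where $A$ depends only on $N$. The last term is $O(H^{-1})$. This is acceptable, because $e^\tau\theta\gg H$, $\cE(H)\ge H^{-1}$ and $\G\ba\cK_R$ has finite volume.
\end{proof}

For $Z=1,2,4,\dots$ write $\lambda\sim Z$ if $Z$ is the least of these numbers with $\lambda\le Z$. Put
$$\cA_R(Z)=Z^{-2}\psum_{\lambda_\bp\sim Z}|E_\bp(\log Z,R)| .$$

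\begin{Prop}\label{boot}
For all $R\ge R_0$ and $\e>0$ we have $\cA_R(Z)\ll_{R,\e}Z^\e$.
\end{Prop}
\begin{proof}
Put $\cM(Z)=1+\sup_{1\le H\le Z}\cE(H)$. We first show that
\begin{equation}\label{AM}
\cA_R(Z)\ll_{R,\e}Z^{10\e}\cM(Z).
\end{equation}
We may assume that $\e<1/4$ and that $Z$ is large. Let $R'$ be large in terms of $R$. Let $\mathcal S$ be the set of $\bv$ such that both $\bv$ and $g_{\log Z}\bv$ are based in $\cK_{R'}$. By \eqref{mean}, applied to the indicator function of $\cK_{R'}$, the measure of $\G\ba\mathcal S$ is $O(Z^{\alpha-2})$.

Take a pair with $\lambda_\bp\sim Z$. Take a unit vector $\nu$ at $m$ with $|w\cdot\nu|\le1/3Z$ whose nearest $\nu(\vartheta)$ has $\vartheta\in E_\bp(\log Z,R)$. Let $\bv$ be based within distance $1$ of $m$ and have the same forward endpoint as $\nu$. These $\bv$ lie in $\mathcal S$ and have measure $\gg|E_\bp(\log Z,R)|/Z$. By \eqref{mw}, $k_p$ and $k_{p'}$ equal $\lambda\pm\lambda'w\cdot\nu$ times a common factor $\asymp1$. So they are $\asymp Z$, and their logarithms differ by at most $1/Z$. By \eqref{coord}, $x_p$ and $x_{p'}$ are bounded. Hence both sources are counted by $n(\bv;\tau,R',Z)$ for $\tau$ in an interval of length $1/Z$. Unfolding gives
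\begin{equation}\label{lower}
\cA_R(Z)\ll\int_{|\tau-\log Z|\le R'}\|n(\cdot\,;\tau,R',Z)\|_{L^2(\G\ba\mathcal S)}^2\,d\tau .
\end{equation}

Fix such a $\tau$. Take $A$ from Lemma \ref{highlow} with $B=3/\e$, and then $K$ with $K^\e\ge4A$. Put
$$H_j=ZK^{-j},\qquad\theta_j=4^jR',\qquad n_j=\frac{H_j}Z\,\|n(\cdot\,;\tau,\theta_j,H_j)\|_{L^2(\G\ba\mathcal S)} .$$
Let $J$ be the last index with $H_J\ge Z^\e$. Then $(4A)^J\le Z^\e$. For $j<J$, let $H=H_{j+1}$ and $e^a=\theta_jH^\omega$. We have $0\le a\le\log Z$, so by convexity $g_a\mathcal S$ is based in $\cK_{R'}$. Also $e^{-R'}H^{1+\omega}\le e^{\tau+a}\le H^B$. Lemma \ref{highlow} at $g_a\bv$, together with \eqref{flow} and the invariance of the Liouville measure, gives
$$n_j\le A\,n_{j+1}+O\big(4^j\cM(Z)^{1/2}\big).$$
A source counted at the last stage has $Z\ll p\cdot z\ll Z\theta_J^2$. By Lemma \ref{rays} there are $O(Z^{\alpha+3\e})$ of them. Since $\alpha<4/3$,
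$$n_J\ll Z^{\e-1}\,Z^{\alpha+3\e}\,Z^{(\alpha-2)/2}=Z^{(3\alpha-4)/2+4\e}\le Z^{4\e}.$$
Hence $n_0\ll Z^{5\e}\cM(Z)^{1/2}$, and \eqref{lower} gives \eqref{AM}.

On the other hand, \eqref{defE} and \eqref{mono} give
$$\cE(H)\ll1+\sum_{Z\le2R_1H^\omega}\cA_{R_1}(Z),$$
where $Z$ is dyadic. As $\omega<1/2$, \eqref{AM} now yields $\cM(H)\ll_\e H^\e\cM(H^{1/2})$ for every $\e>0$. Iterating $O(\log\log H)$ times, we find $\cM(H)\ll_\e H^{3\e}$. Insert this in \eqref{AM}.
\end{proof}

\section{Escape of bisecting planes}
We now improve \eqref{mono} by a power. Fix $R\ge R_0$. All constants in this section are independent of the pair $\bp$. For $C\in\cP$, the function $q_C(\vartheta)=v_C\cdot(m+\nu(\vartheta))$ is a trigonometric polynomial of degree at most one. For an arc $I$ of length $|I|\le1$ with midpoint $\vartheta_I$, put $z_I=z(-\log|I|,\vartheta_I)$ and
$$\kappa_C(I)=|I|^{-1}\sup_I|q_C|,\qquad\kappa(I)=\min\big(1,\inf_C\kappa_C(I)\big).$$
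The null vectors $(m+\nu(\vartheta))/|I|$, $\vartheta\in I$, have norm $\asymp1$ at $z_I$, and seen from $z_I$ they fill an arc of length $\asymp1$. So if $v_C^\flat$ is the projection of $v_C$ to $w^\perp$, then
\begin{equation}\label{flat}
\kappa_C(I)\asymp|v_C^\flat|_{z_I}.
\end{equation}
Thus $\kappa_C(I)$ is small when $\Pi_C$ is close to the bisecting plane near $z_I$. By \eqref{few}, only $O(1)$ circles have $\kappa_C(I)\le1$.

\begin{Lem}\label{start}
We have $\kappa(I)\gg|I|$.
\end{Lem}
\begin{proof}
By \eqref{flat} it suffices to show that $|v_C^\flat|_m\gg1$. Suppose that this norm tends to $0$ along a sequence of $(\bp,C)$. Then $v_C\cdot m\to0$ and $|v_C\cdot w|\to1$. The two numbers $\lambda\,v_C\cdot m\pm\lambda'\,v_C\cdot w$ are $v_C\cdot p$ and $v_C\cdot p'$, and are bounded below. So $\lambda$ is bounded. We may then assume that $\bp$ is constant, and by \eqref{few} that $C$ is constant. Thus $v_C=\pm w$, and $v_C\cdot p=-v_C\cdot p'=\mp\lambda'$.

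For the orbit of circles this is impossible, because $\lambda'>1$ while $v_C\cdot v_{C'}\ge-1$. For $\G\xi$ it says that $\cP$ has two opposite nonzero curvatures. But the strip packing has no negative curvature, and in a bounded packing every inner circle is smaller than the outer one.
\end{proof}

\begin{Lem}\label{hole}
For each $\kappa_0>0$ there is an integer $K\ge2$ with the following property. If $\kappa(I)\ge\kappa_0$ and $I$ is cut into $K$ equal arcs, then one of them, $J$, is disjoint from $E_\bp(-\log|J|,R)$.
\end{Lem}
\begin{proof}
We first note that a circular arc contained in $\Lambda$ lies on a circle of $\cP$. The closed triangles of a given generation cover $\Lambda$ and meet only at points of tangency, and their spherical diameters tend to $0$ with the generation. So the arc passes through a point of tangency. In strip coordinates at that point it contains a half-line, necessarily horizontal. A horizontal half-line strictly inside the strip enters the largest discs, so this one lies on a boundary line.

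Suppose now that for every $K$ there is a counterexample $(\bp,I)$. By \eqref{mono}, $z_I\in\cK_{R+1}$. Choose isometries $h_K$ taking $z_I$ to $o$ and the bisecting plane to a fixed plane $\Pi$. Along a subsequence, the images of the ideal arcs determined by $I$ converge to a nondegenerate arc $I_\infty\subset\partial\Pi$. Every point of $I_\infty$ is a limit of points of $h_K\cK_R$. It suffices to find circles $C_K$ such that $h_Kv_{C_K}$ converges to a vector orthogonal to the null vectors of $I_\infty$. That vector is then normal to $\Pi$, so $\kappa(I)\to0$ by \eqref{flat}, a contradiction.

If $z_I$ stays bounded modulo $\G$, we may assume that $h_K\to h$. Then $I_\infty\subset h\Lambda$, and the first paragraph provides the circle. Otherwise we may assume that the height of $z_I$ tends to infinity in suitable strip coordinates. Let $v^\pm$ be the vectors of the two lines. Then $v^\pm\cdot z_I\ge-\sinh(R+1)$ and $|v^++v^-|_{z_I}\to0$. So along a subsequence $h_Kv^\pm\to\pm v$. Both $v$ and $-v$ are nonnegative on the null vectors of $I_\infty$, so $v$ is orthogonal to them.
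\end{proof}

\begin{Prop}\label{porous}
For each $\mu\in(0,1)$ there is $s>0$ such that for all $r\ge0$ and all arcs with $|I|\le1$,
$$|I\cap E_\bp(r,R)|\ll|I|\,\big(\kappa(I)\,(|I|e^r)^\mu\big)^{-s}.$$
\end{Prop}
\begin{proof}
Cut $I$ into $K$ equal arcs $J$. By the Remez inequality, the part of $I$ where $|q_C|<u\sup_I|q_C|$ has measure $O(u^{1/2}|I|)$. So the proportion of $J$ with $\kappa_C(J)<uK\kappa_C(I)$ is $O(u^{1/2})$. In particular, every $J$ has $\kappa_C(J)\ge c_1\kappa_C(I)/K$, with an absolute $c_1\in(0,1]$.

Suppose that $\kappa(I)\le c_1K^{-2}$ and $u\le1$. Then $\kappa(J)<uK\kappa(I)$ can only be caused by one of the $O(1)$ circles with $\kappa_C(I)\le1$. So it holds for a proportion $O(u^{1/2})$ of the $J$. For $0<s\le\frac14$ it follows that the mean of $\kappa(J)^{-s}$ is at most $e^{c_2s}(K\kappa(I))^{-s}$, with $c_2$ independent of $K$ and $s$. Fix $K=K_1\ge2$ with $K_1^{1-\mu}\ge e^{c_2}$. Then
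\begin{equation}\label{drift}
\frac1K\sum_J\big(\kappa(J)K^{-\mu}\big)^{-s}\le\kappa(I)^{-s}.
\end{equation}

If instead $\kappa(I)>c_1K_1^{-2}$, take $K=K_2$ from Lemma \ref{hole}, and omit from the sum the arc provided by that lemma. The left side of \eqref{drift} is then at most $(1-1/K_2)(K_2^{1+\mu}/c_1)^s\kappa(I)^{-s}$. So \eqref{drift} holds again once $s$ is small enough.

The proposition is trivial, with a suitable constant, when $|I|e^r\le\max(K_1,K_2)$. For longer arcs, the omitted arc misses $E_\bp(r,R)$ by \eqref{mono}. So \eqref{drift} passes the bound, with the same constant, from the arcs $J$ to $I$. Induction on the length finishes the proof.
\end{proof}

\noindent{\bf Proof of Theorems \ref{high} and \ref{escape}:}
We claim that, for both orbits and some $\eta>0$,
\begin{equation}\label{gain}
\cE(H)\ll H^{-\eta}.
\end{equation}
Since $\omega<1/2$, we can choose $\mu<1$ with $\mu':=\mu-\omega(1+\mu)>0$. Let $H$ be large and $\lambda_\bp\sim Z\le2R_1H^\omega$. Cut the circle of directions into arcs of length between $1/2Z$ and $1/Z$. By \eqref{mono}, an arc that meets $E_\bp(\log H,R_1)$ lies in $E_\bp(\log Z,R_1+1)$. Lemma \ref{start} and Proposition \ref{porous} give
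$$|E_\bp(\log H,R_1)|\ll\big(Z^{-1}(H/Z)^\mu\big)^{-s}\,|E_\bp(\log Z,R_1+1)| ,$$
and the first factor is $O(H^{-s\mu'})$. Summing with Proposition \ref{boot}, we obtain $\cE(H)\ll H^{-\eta_0}+H^{\e-s\mu'}$, which proves \eqref{gain}.

Since $t_H\le t_0+\frac32\log H$, Theorem \ref{escape} follows from Proposition \ref{energy} and \eqref{sat}, and Theorem \ref{high} follows from Proposition \ref{bilinear}(2). \qed

\section{Circle counting with a sharp cut-off}
\noindent{\bf Proof of Theorem \ref{main}:}
We may ignore the circles with $b_C\le0$. Put $T=e^L$ and $k(r)=e^{-r}\mathbf 1_{r\ge0}$, so that $(\partial+1)k=\delta_0$. Then
$$(k*\fm)(L)=N^{\cP}(T)/T,\qquad(k*\alpha c_{\cP}e^{\beta r})(L)=c_{\cP}T^\beta .$$
Let $\fm_0=\fm-\alpha c_{\cP}e^{\beta r}dr$. Take $\Phi_H$ from Lemma \ref{moll} with $N=2$, and put $\Omega_H=\Phi_H*\Phi_H$.

Fix a power of two $H_0$. By Proposition \ref{bilinear}(1), $(\Omega_{H_0}*\fm)(L)=c\,e^{\beta L}+o(1)$ for some $c$. Since $\Omega_{H_0}*e^{\beta r}=e^{\beta r}$, \eqref{ko} forces $c=\alpha c_{\cP}$. Thus $\Omega_{H_0}*\fm_0$ is bounded on $\R$ and tends to $0$ at $+\infty$. As $k$ is integrable,
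\begin{equation}\label{low}
(k*\Omega_{H_0}*\fm_0)(L)\to0\qquad\text{as }L\to\infty .
\end{equation}

Let $H_1\asymp T^{1/3}$ be a power of two with $T_0H_1^3\le e^{-2}T$. Let $\varrho\ge0$ be a fixed bump function rescaled to have mass one and support in $[-1/4H_1,1/4H_1]$, and put $\varrho_2=\varrho*\varrho$. With $H$ running over powers of two,
\begin{equation}\label{split}
\varrho_2*k=\varrho_2*k*\Omega_{H_0}+\varrho_2*\sum_{H_0\le H<H_1}a_H*b_H+a_{H_1}*b_{H_1},
\end{equation}
where
\begin{align*}
a_H&=k*(\Phi_{2H}-\Phi_H),& b_H&=\Phi_{2H}+\Phi_H\qquad(H<H_1),\\
a_{H_1}&=k*(\delta_0-\Omega_{H_1})*\varrho,& b_{H_1}&=\varrho .
\end{align*}
For each $H\le H_1$ we have $\|a_H\|_\infty\ll1$. By Lemma \ref{moll}, $a_H=D^2F$ with $F$ smooth and supported in $[-1/H,1/H]$. So $a_H*b_H=f*g$ for the $H$-pulses $f=DF$ and $g=Db_H$, which satisfy $\|f'\|_\infty\ll H^{-4}$ and $\|g\|_\infty\ll H^6$. Pulses annihilate $e^{\beta r}$, so Theorem \ref{high} gives
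$$(a_H*b_H*\fm_0)(L')\ll H^{-\eta}\qquad\text{for }L'\ge L-2 .$$
Sum over $H$ and use \eqref{low} and \eqref{split}. For $L_\pm=L\pm1/H_1$ we get
$$(\varrho_2*k*\fm)(L_\pm)=c_{\cP}T^\beta\big(1+O(1/H_1)\big)+O(H_0^{-\eta})+o(1).$$

Since $\varrho_2\ge0$ and $N^{\cP}$ is increasing, the values at $L_-$ and $L_+$ bound $N^{\cP}(T)/T$ from below and from above, up to factors $1+O(1/H_1)$. Therefore
$$N^{\cP}(T)/T-c_{\cP}T^\beta=O(T^{\beta-1/3})+O(H_0^{-\eta})+o(1).$$
Here $\beta<1/3$, and the implied constants do not depend on $H_0$. Let $T\to\infty$, and then $H_0\to\infty$. \qed

\end{document}
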